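# The capacities of broadcast, interference and confidential multiple-access channels are uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liang and Poor gave a single-letter formula for the secrecy capacity region of the multiple-access channel with one confidential message. The case of two confidential messages has remained open. We prove that no algorithm approximates its sum capacity to within any fixed number of bits. The same holds for the two-user multiple-access wiretap channel and, with no secrecy constraint, for the two-user interference channel and the two-receiver broadcast channel. All channels are memoryless, with finite alphabets and rational transition probabilities. Hence none of these four capacity regions has a single-letter or finite-letter formula with computable cardinality bounds.

## 1. Introduction

### 1.1 The four problems

In each model there are two independent uniform messages $M_1,M_2$. Encoders may randomize, there is no feedback, and the average error probability must tend to zero. We write $C$ for the supremum of the achievable sum rates $R_1+R_2$, in bits per channel use.

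- **Broadcast channel (BC)** $p(y_1,y_2|x)$. One encoder knows both messages, and receiver $j$ decodes $M_j$.
- **Interference channel (IC)** $p(y_1,y_2|x_1,x_2)$. Encoder $j$ knows only $M_j$, and receiver $j$ decodes $M_j$.
- **Multiple-access channel with confidential messages (GMAC)** $p(y,y_1,y_2|x_1,x_2)$. User $j$ sends $M_j$ and passively observes $Y_j^n$. The destination decodes both messages from $Y^n$. We require $I(M_1;Y_2^n,X_2^n,M_2)=o(n)$, and symmetrically for $M_2$.
- **Multiple-access wiretap channel (MAC-WT)** $p(y,z|x_1,x_2)$. User $j$ sends $M_j$, and the destination decodes both messages. We require $I(M_1,M_2;Z^n)=o(n)$.

### 1.2 Previous results

For the GMAC with a common message and one confidential message, Liang and Poor determined the secrecy capacity region and evaluated it for binary and Gaussian channels [1,2]. For two confidential messages they gave an inner bound. The MAC-WT, studied by Tekin and Yener [3], is also open in general.

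For the BC and IC, the classical inner bounds are those of Marton [4] and Han–Kobayashi [5]. Nair, Xia and Yazdanpanah [6] showed that the latter is not tight. Huang, Liu and Liu [7] recently showed that the former is not tight. Both results exhibit a gain from coding over two letters. They leave open whether some other finite-letter formula gives the capacity region.

Körner [8] discussed the general question of whether single-letter characterizations exist. Uncomputability is known for channels with memory [9,10], and Agarwal [11] raised the question for memoryless networks. Exact solvability of network coding [12] and membership in the almost entropic cone [13] are undecidable. Those are exact decision problems with unboundedly many terminals or variables. Li [14] expressed capacity regions by first-order formulas with auxiliary variables of unbounded cardinality, which yield no algorithm. To my knowledge, computability of $C$ was open for each of the four models above.

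### 1.3 New results

**Theorem 1.** There is an algorithm that takes a Turing machine $T$ and an integer $\Delta\ge1$, and outputs an integer $\theta^*$ and one channel of each of the four types. The channels have finite alphabets and rational transition probabilities, and each satisfies
$$T\text{ halts}\ \Longrightarrow\ C\ge\theta^*,\qquad\quad T\text{ does not halt}\ \Longrightarrow\ C\le\theta^*-\Delta .$$
The IC is one-sided, and the BC is that IC with its transmitters merged. The secrecy statements also hold under strong secrecy, where $o(n)$ is replaced by $o(1)$.

By a *finite-letter formula* we mean an algorithm that assigns to each channel a region
$$\{(R_1,R_2)\ge0:\ \text{there is }p\text{ with }F_j(p,R_1,R_2)\ge0\text{ for }j=1,\dots,J\}.$$
Here $p$ ranges over the distributions on a finite product set specified by the algorithm. Each $F_j$ is built from rational numbers, the rates, the entries of $p$ and the entropies of its marginals, using $+,\times,\min,\max$. This allows Markov and independence constraints, any computable number of channel uses, and auxiliary variables with computable cardinality bounds.

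**Corollary 2.** Fix one of the four models and a constant $\Delta\ge0$.

1. No algorithm computes $C$ to within $\Delta$ bits for all channels.
2. No finite-letter formula has maximal sum rate within $\Delta$ bits of $C$ for all channels. In particular, none gives the capacity region.

Marton's bound has computable cardinality bounds [15], as does the Han–Kobayashi bound. So for every $\ell$, their $\ell$-letter versions fall short of the sum capacity by arbitrarily many bits per channel use.

The alphabets in Theorem 1 grow with $T$ and $\Delta$. We make no claim about a fixed alphabet size or about Gaussian channels.

### 1.4 Idea of the proof

Each input letter contains several *ports*. At each port the two inputs jointly query a fixed random-like function, at a cost of $c$ bits of rate. Two ports, possibly at different times, pay only once if they make the same query. Half of the name used in each query must carry fresh information, which limits how much sharing is possible.

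The main step, Theorem 6, shows that every code paying about $c/2$ bits per port must match up almost all ports in pairs. Such matchings define permutations of the time indices. Short tags carried by the ports then test the local structure of these permutations. Whether such a test can be passed is undecidable, by the work that refuted the Aldous–Lyons conjecture [16,17].

## 2. Tools

Logarithms are to base 2. All constants in $O(\cdot)$ are absolute. We use four elementary facts.

- **(F1)** $I(X;S|J)\le I(X;S)+H(J)$.
- **(F2)** $I(X;S|f(X),g(S))\le I(X;S)$.
- **(F3)** The positive part of $\log\frac{p(X|S,J)}{p(X|J)}$ has mean at most $I(X;S|J)+1$. Indeed, its negative part has mean at most $(\log e)/e$.
- **(F4)** If $R_t$ contains each element $p$ of a finite set independently with probability $t$, then $\frac{d}{dt}\mathbb E\psi(R_t)=\sum_p\mathbb E[\psi(R_t\cup p)-\psi(R_t\setminus p)]$ for every set function $\psi$.

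### 2.1 The undecidable problem

Let $\Sigma$ be a finite nonempty set, $\Omega$ a ball about the identity $1$ in the free group on $\Sigma$, and $\mathcal A$ a family of subsets of $\Omega$. Choosing a permutation of $[n]$ for each generator defines an action of the free group. Call $i\in[n]$ *accepted* if $\{w\in\Omega:wi=i\}\in\mathcal A$, and *rejected* otherwise.

**Theorem 3 (Bowen–Chapman–Lubotzky–Vidick [16]; Bowen–Chapman–Vidick [17]).** From a Turing machine $T$ one can compute $(\Sigma,\Omega,\mathcal A)$ and a rational $\lambda>0$ with the following properties.

- If $T$ halts, there are finite actions with an arbitrarily small fraction of rejected points.
- If $T$ does not halt, every finite action has at least a fraction $\lambda$ of rejected points.

This is shown in [16, Theorems 7.3 and 7.4 and the proof of Corollary 7.5], with Theorem 7.4 proved in [17]. There a *subgroup test* is a distribution on finitely many challenges, each inspecting finitely many words of a point stabilizer. The supremum of the pass probability over finite actions is $1$ if $T$ halts, and at most $1-\lambda$ otherwise.

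To obtain our form, let $\Omega$ contain all inspected words and let $\mathcal A$ consist of the sets passing every challenge of positive probability. The rejected fraction is at least the failure probability, and at most the failure probability divided by the least positive challenge probability.

### 2.2 A dictatorship lemma

Let $R$ contain each element of a finite set independently with probability $\rho$. Put $\chi_q=(1[q\in R]-\rho)/\sqrt{\rho(1-\rho)}$. The products $\prod_{q\in J}\chi_q$ form an orthonormal basis. For a $\{0,1\}$-valued function $F$ of $R$, write
$$\mu=\mathbb EF,\qquad \xi=\sum_{|J|\ge2}\hat F(J)^2 .$$
The following is a biased form of the Friedgut–Kalai–Naor theorem [18]. We include a proof to track the dependence on $\rho$.

**Lemma 4.** If $\rho$ is sufficiently small, $|\mu-\rho|\le\rho^3$ and $\xi\le\rho^7$, then $\Pr(F\ne1[q\in R])=O(\rho^4)$ for some $q$.

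*Proof.* Let $\ell=\mu+\sum_q a_q\chi_q$ be the part of $F$ of degree at most one. Then $s:=\sum_q a_q^2=\mu(1-\mu)-\xi\ge\rho/2$. The function
$$Q=\ell^2-\ell=(\ell-F)(\ell+F-1)$$
has degree at most two, and $\|Q\|_1\le2\sqrt\xi$.

Hypercontractivity [19, Theorem 10.21] gives $\|Q\|_4\le3\rho^{-1/2}\|Q\|_2$. Together with $\|Q\|_2\le\|Q\|_1^{1/3}\|Q\|_4^{2/3}$, this gives $\|Q\|_2\le9\|Q\|_1/\rho$. The degree-two coefficients of $Q$ are $2a_qa_{q'}$, so
$$s\,(s-\max_q a_q^2)\le s^2-\sum_q a_q^4\le\|Q\|_2^2=O(\rho^5).$$
Thus $\|F-\mu-a_q\chi_q\|_2^2=O(\rho^4)$ for some $q$.

Rounding $\mu+a_q\chi_q$ gives a Boolean function of the single coordinate $q$ that differs from $F$ with probability $O(\rho^4)$. Its mean is $\rho+O(\rho^3)$, so it is $1[q\in R]$. ∎

## 3. A relation that charges for distinct queries

From now on $k$ is an integer larger than an absolute constant, and
$$\varepsilon=1/k,\qquad c=k^2,\qquad b=k^3,\qquad K=k^4,\qquad d=k^5 .$$
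A *name* is an element of $\mathcal N=\{0,1\}^d\times\{0,1\}^d$, so it has two halves. A *colour* is an element of $\{0,1\}^K$. Put
$$\mathcal X=\{0,1\}^K\times\mathcal N,\qquad \mathcal S=\mathcal N\times\{0,1\}^c .$$
Both sets have size at most $2^{2d+K}$. Given $\varphi:\mathcal X\times\mathcal N\to\{0,1\}^c$, write $x\sim(y,z)$ if $\varphi(x,y)=z$.

A random variable is *light* at an outcome if the value it takes there has probability at most $2^{-10c}$.

**Lemma 5.** From $k$ one can compute $\varphi$ with the following property. Let $j\in\{1,2\}$, and let $X_1,\dots,X_j\in\mathcal X$ and $S_1,\dots,S_j\in\mathcal S$ be jointly distributed, with $X_i\sim S_i$ almost surely. Let $\mathcal E$ be the event that each of these $2j$ variables is light. Then
$$I(X_1,\dots,X_j;S_1,\dots,S_j)\ \ge\ c\,\mathbb E\big[1_{\mathcal E}\,|\{X_1,\dots,X_j\}|\big]-3 .$$

The proof follows the probabilistic construction of two-source extractors and their non-malleable variant [20,21].

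*Proof.* Put $L=2^{3c}$. A list of at most $L$ tuples in $\mathcal X^j$ is *clean* if all entries of all its tuples are distinct. A list of at most $L$ tuples in $\mathcal S^j$ is *clean* if, for each position $i\le j$, the names in position $i$ are distinct. Tuples $x,s$ are *compatible* if $x_i\sim s_i$ for all $i$. We require:

> For $j=1,2$, any two clean lists, one on each side, have at most $2\cdot2^{-jc}L^2$ compatible pairs.

Choose $\varphi$ uniformly at random. For two fixed clean lists, all the relevant arguments of $\varphi$ are distinct. The pairs are therefore compatible independently, each with probability $2^{-jc}$. By Chernoff's bound, the requirement fails for these lists with probability at most $\exp(-2^cL/3)$. For each $j$ there are at most $2^{14dL}$ pairs of lists. Since $2^c/d\to\infty$, a suitable $\varphi$ exists for large $k$, and exhaustive search finds one.

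Let $Q$ be the product of the laws of $(X_i)_{i\le j}$ and $(S_i)_{i\le j}$. Let $\mathcal G_j$ be the set of compatible pairs $(x,s)$ in which all entries are light and $x_1,\dots,x_j$ are distinct.

Independently draw $L$ samples from each of the two laws. Discard tuples with an entry that is not light, and discard left tuples with a repeated entry. The remaining lists fail to be clean with probability at most
$$\binom L2\big(4\cdot2^{-10c}+2\cdot2^{-9c}\big)\le2^{-2c}.$$
Their expected number of compatible pairs is $L^2Q(\mathcal G_j)$. Hence $Q(\mathcal G_j)\le3\cdot2^{-jc}$.

For $j=1$ put $\psi=c1_{\mathcal G_1}$. For $j=2$ put $\psi=c1_{\mathcal G_1}+c1_{\mathcal G_2}$, where $\mathcal G_1$ refers to the first coordinates. In both cases $\mathbb E_Q2^\psi\le7$. Now apply $D(P\|Q)\ge\mathbb E_P\psi-\log\mathbb E_Q2^\psi$, with $P$ the true joint law. ∎

Fix this $\varphi$. We also apply Lemma 5 to conditional laws, in which case lightness refers to conditional probabilities.

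## 4. Near-optimal distributions contain a matching

Let $P$ be a set of $m$ *ports*, each with a sign $+$ or $-$. The *own half* of a name at a port is its first half if the sign is $+$, and its second half otherwise.

Let $X=(X_p)\in\mathcal X^P$ and $S=(S_p)\in\mathcal S^P$ be jointly distributed, with $X_p\sim S_p$ for all $p$. Let $A_p$ and $B_p$ be the own halves of the names in $X_p$ and $S_p$, and put $A=(A_p)$, $B=(B_p)$.

**Theorem 6.** There is an absolute constant $C_1$ such that the following holds for all large $k$ and all $m$. Suppose
$$H(A)\ge(d-c)m,\qquad H(B)\ge(d-c)m,\qquad I(X;S)\le(\tfrac12+\varepsilon)cm .$$
Then there is a random partial matching $\mathcal M$ of $P$, jointly distributed with $(X,S)$, such that:

1. every pair $\{p,q\}\in\mathcal M$ has opposite signs and satisfies $X_p=X_q$;
2. the expected number of unmatched ports is at most $C_1\varepsilon^{1/10}m$;
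3. $H(\mathcal M)\le cm$.

*Proof.* Let $W$ denote either $X$ or $S$, and let $O$ be the corresponding vector $A$ or $B$.

For a fixed $R\subseteq P$, the *list of $p$ given $W_R$* is the set of values of $W_p$ whose conditional probability given $W_R$ is at least $2^{-K}$. It has at most $2^K$ members. Let $D_W(R)$ be the set of ports whose value lies in their list. This random set is a function of $W$, and it contains $R$. Put
$$f_p^W(R)=1[p\in D_W(R\setminus p)].$$
Thus each outcome of $W$ defines a Boolean function $f_p^W$ on the subsets of $P\setminus p$.

For $t\le\frac12$, let $(R_t,R'_t)$ be random disjoint sets, independent of $(X,S)$. Each port independently lies in $R_t$ with probability $t$, in $R'_t$ with probability $t$, and otherwise in neither. Define the polynomials
$$h_W(t)=\frac{\mathbb E\,H(W_{R_t})}{dm},\qquad u_W(t)=\frac1m\sum_p\mathbb Ef_p^W(R_t),\qquad \gamma_{WW'}(t)=\frac1m\sum_p\mathbb Ef_p^W(R_t)f_p^{W'}(R'_t).$$
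Entropies involving these sets are computed for fixed sets and then averaged.

**Step 1: two entropy bounds.** We can describe $W_p$ by saying whether it lies in its list, and then giving its list position or its value. Hence
$$H(W_p|W_{R\setminus p})\le1+K+2d\,(1-\mathbb Ef_p^W(R)).$$
By (F4),
$$h_W'(t)\le2(1-u_W(t))+O(\varepsilon).\tag{1}$$

Next, for any fixed $R,R'$,
$$d\,\mathbb E|D_W(R)\cap D_W(R')|\le I(W_R;W_{R'})+O(\varepsilon dm).\tag{2}$$
To prove this, let $J$ specify the intersection $D$ and the two list positions of each port in it. Then $H(J)\le(2K+1)m$. The vector $O_D$ is a function of $(J,W_R)$ and also of $(J,W_{R'})$. By (F1),
$$H(O_D|J)\le I(W_R;W_{R'}|J)\le I(W_R;W_{R'})+H(J).$$
On the other hand,
$$(d-c)m\le H(O)\le H(J)+H(O_D|J)+d(m-\mathbb E|D|).$$
These two inequalities prove (2). Taking $R=R'=R_t$ in (2) gives
$$t+(1-t)u_W(t)\le h_W(t)+O(\varepsilon).\tag{3}$$

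**Step 2: revealing one side of each port.** Give each port an independent uniform time in $[0,\frac12]$ and an independent fair coin. In order of time, reveal either $X_p$ or $S_p$, according to the coin.

By the chain rule, either choice decreases $I(X;S\mid\text{past})$ by at least $I(X_p;S_p\mid\text{past})$. If $p$ has time $t$, its past is $(X_R,S_{R'})$, where $(R,R')$ is distributed as $(R_t\setminus p,R'_t\setminus p)$. Therefore
$$I(X;S)\ge2\int_0^{1/2}\sum_p\mathbb E\,I(X_p;S_p|X_R,S_{R'})\,dt.\tag{4}$$

Suppose $f_p^X(R)=0$ but $X_p$ is not light given $(X_R,S_{R'})$. Then
$$\log\frac{p(X_p|X_R,S_{R'})}{p(X_p|X_R)}>K-10c\ge K/2 .$$
By (F3), this has probability at most $2(I(X_p;S|X_R)+1)/K$. By (F4) applied to $\psi(R)=I(X_R;S)$,
$$\int_0^{1/2}\sum_p\mathbb E\,I(X_p;S|X_R)\,dt\le I(X;S)\le cm .$$
So these exceptional probabilities, summed over $p$ and integrated over $t$, total $O(\varepsilon m)$. The same holds with $X$ and $S$ exchanged.

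Outside the exceptional events, $f_p^X(R)=f_p^S(R')=0$ implies that both variables are light. Lemma 5 with $j=1$ and (4) now give
$$\tfrac12+\varepsilon\ge2\int_0^{1/2}(1-u_X-u_S+\gamma_{XS})\,dt-O(\varepsilon).$$
With $w_W(t)=t-u_W(t)$, this reads
$$\int_0^{1/2}(w_X+w_S+\gamma_{XS})\,dt\le O(\varepsilon).\tag{5}$$

**Step 3: the bounds are nearly tight.** Fix a side, drop its subscript, and put $y(t)=h(t)-2t+t^2$. By (1) and (3), there is an absolute constant $C_0$ such that
$$e_1=2w-y'+C_0\varepsilon\qquad\text{and}\qquad e_2=y+(1-t)w+C_0\varepsilon$$
are nonnegative on $[0,\frac12]$. Eliminating $w$ gives
$$y'+\frac{2y}{1-t}=\frac{2e_2}{1-t}-e_1+O(\varepsilon).$$
Since $y(0)=0$,
$$y(t)=(1-t)^2\int_0^t\Big(\frac{2e_2(s)}{(1-s)^3}-\frac{e_1(s)}{(1-s)^2}\Big)ds+O(\varepsilon).\tag{6}$$
Integrating $2w=y'+e_1-C_0\varepsilon$ and using (6) at $t=\frac12$ yields
$$2\int_0^{1/2}w=\int_0^{1/2}\Big[\frac{e_2(s)}{2(1-s)^3}+\Big(1-\frac1{4(1-s)^2}\Big)e_1(s)\Big]ds+O(\varepsilon).$$

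Both weights are nonnegative on $[0,\frac12]$ and at least $\frac12$ on $[0,\frac14]$. Substituting into (5) shows that $\int_0^{1/2}\gamma_{XS}=O(\varepsilon)$, and that $\int_0^{1/4}(e_1+e_2)=O(\varepsilon)$ on each side. By (6) and the definition of $e_2$,
$$h_W(t)=2t-t^2+O(\varepsilon)\quad(0\le t\le\tfrac14),\qquad\int_0^{1/4}|w_W|=O(\varepsilon).\tag{7}$$

By averaging, we can fix $\rho\in[\varepsilon^{1/10},2\varepsilon^{1/10}]$ with
$$u_X(\rho)=\rho+O(\rho^9),\qquad u_S(\rho)=\rho+O(\rho^9),\qquad\gamma_{XS}(\rho)=O(\rho^9).\tag{8}$$
Apply (2) to $(R_\rho,R'_\rho)$, whose union is distributed as $R_{2\rho}$. By (7),
$$2\rho\,u_W(\rho)+(1-2\rho)\gamma_{WW}(\rho)\le2h_W(\rho)-h_W(2\rho)+O(\varepsilon)=2\rho^2+O(\varepsilon).$$
Hence
$$\gamma_{XX}(\rho)=O(\rho^9),\qquad\gamma_{SS}(\rho)=O(\rho^9).\tag{9}$$

**Step 4: most ports have a single partner.** Put $F_p=\max(f_p^X,f_p^S)$. Let $\overline{\mathbb E}$ denote the average over a uniform port $p$ and over $(X,S)$. By (8) and (9),
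$$\overline{\mathbb E}\;\mathbb E_{R_\rho,R'_\rho}\,F_p(R_\rho)F_p(R'_\rho)=O(\rho^9).$$
So $F_p$ is typically the indicator of an almost intersecting family. We use the spectral proof of the Erdős–Ko–Rado theorem, as in Friedgut [22].

Let $\mu,\xi$ be the quantities of §2.2 for $F_p$, on the ground set $P\setminus p$. Put $r=\rho/(1-\rho)$. Since $\mathbb E\chi_q(R_\rho)\chi_q(R'_\rho)=-r$, for each fixed outcome of $(X,S)$ we have
$$\begin{aligned}\mathbb E\,F_p(R_\rho)F_p(R'_\rho)&=\sum_J(-r)^{|J|}\hat F_p(J)^2\\&\ge\mu^2-r(\mu-\mu^2-\xi)-r^3\xi\\&=(1+r)\big[(\mu-\rho)^2+\rho(\mu-\rho)+r(1-r)\xi\big].\end{aligned}$$
Also $\overline{\mathbb E}\mu\ge u_X(\rho)\ge\rho-O(\rho^9)$. Averaging the display therefore shows that $\overline{\mathbb E}(\mu-\rho)^2$, $\overline{\mathbb E}\xi$ and $\overline{\mathbb E}\mu-\rho$ are all $O(\rho^8)$. Since $F_p\ge f_p^W$, we also get
$$\overline{\mathbb E}\Pr_{R_\rho}(F_p\ne f_p^W)=\overline{\mathbb E}\mu-u_W(\rho)=O(\rho^8).$$

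By Markov's inequality, except for a set of $(p,X,S)$ of probability $O(\rho)$, each of $(\mu-\rho)^2$, $\xi$, $\Pr(F_p\ne f_p^X)$ and $\Pr(F_p\ne f_p^S)$ is at most $\rho^7$. Lemma 4 then supplies a port $q\ne p$ such that, for both $W=X$ and $W=S$,
$$\Pr_{R_\rho}\big(f_p^W(R_\rho)\ne1[q\in R_\rho]\big)\le\rho^2.\tag{10}$$

For a given side, at most one $q$ satisfies (10), because two different coordinates disagree with probability $2\rho(1-\rho)$. Call it $\pi^W(p)$ when it exists. The partial map $\pi^W$ is a function of $W$ alone.

Let $G_0$ be the set of ports where $\pi^X$ and $\pi^S$ are defined and equal, and let $\pi$ be their common restriction to $G_0$. We have shown that $\mathbb E|P\setminus G_0|=O(\rho m)$. Given $G_0$, the map $\pi$ is a function of $X$ and also a function of $S$. By (F1),
$$H(\pi)\le m+I(X;S|G_0)\le I(X;S)+2m.\tag{11}$$

**Step 5: conditioning makes the dependence exact.** Draw a fresh $R$ distributed as $R_\rho$. Let $G$ be the set of $p\in G_0$ with $f_p^W(R\cup\pi(p))=1$ on both sides. The set $R\cup q$ has the law of $R$ conditioned on $q\in R$. So by (10), each $p\in G_0$ is omitted with probability at most $2\rho$. Thus $\mathbb E|P\setminus G|=O(\rho m)$.

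Let $J_W$ record, for each $p\in G$, the position of $W_p$ in its list given $W_{(R\setminus p)\cup\pi(p)}$. These are the lists defined above from the original law. Put
$$\Lambda=(R,G_0,G,\pi,X_R,S_R,J_X,J_S).$$
This variable has three properties.

- Given $\Lambda$, for each $p\in G$ and each side, $W_p$ is a function of $W_{\pi(p)}$.
- We have $H(\Lambda)\le3m+H(\pi)+2\rho m(2d+K)+2Km=O(\rho dm)$.
- Given $(R,G_0,G)$, every other entry of $\Lambda$ is a function of $X$ or of $S$.

By the third property, (F2) and (F1),
$$I(X;S|\Lambda)\le(\tfrac12+\varepsilon)cm+3m.\tag{12}$$

Write $H_*$ and $I_*$ for entropy and information conditional on a particular value of $\Lambda$. Put $\eta_A=dm-H_*(A)$ and $\eta_B=dm-H_*(B)$. These are nonnegative. By the second property their means are $O(\rho dm)$.

Consider the directed graph on $P$ with arcs $p\to\pi(p)$ for $p\in G$. It has no loops, and its out-degrees are at most one. Each weak component therefore has a vertex reachable from all its vertices. On each side, the value at that vertex determines the whole component, so the component has $H_*$-entropy at most $2d+K$.

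If $m_3$ ports lie in components of size at least three, then
$$H_*(A)\le d(m-m_3)+(2d+K)m_3/3\le dm-dm_3/4 .$$
Hence $\mathbb Em_3=O(\rho m)$. Isolated vertices lie outside $G$. If $E_1,\dots,E_N$ are the two-element components, it follows that
$$\mathbb EN\ge m/2-O(\rho m).\tag{13}$$

**Step 6: partners have equal $X$-values.** Write $S_{<i}=(S_{E_1},\dots,S_{E_{i-1}})$ and $E=\bigcup_iE_i$. Define the nonnegative deficits
$$\delta_i^A=2d-H_*(A_{E_i}|S_{<i}),\qquad\delta_i^B=2d-H_*(B_{E_i}|S_{<i}).$$
We have $H_*(A_E)\ge2dN-\eta_A$ and $H_*(S_E)\ge H_*(B_E)\ge2dN-\eta_B$. Therefore
$$\sum_i\delta_i^A\le2dN-H_*(A_E|S)\le\eta_A+I_*(X;S).$$
Since $H_*(S_{E_i})\le2d+K$, we also have
$$\begin{aligned}H_*(B_{E_i}|S_{<i})&\ge H_*(S_{E_i}|S_{<i})-H_*(S_{E_i}|B_{E_i})\\&\ge H_*(S_{E_i}|S_{<i})+H_*(B_{E_i})-2d-K .\end{aligned}$$
Summing gives $\sum_i\delta_i^B\le2\eta_B+KN$. Thus $\mathbb E\sum_i(\delta_i^A+\delta_i^B)=O(\rho dm)$.

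Call $E_i=\{p,q\}$ *bad* if $A_p=A_q$, or if one of $X_p,X_q,S_p,S_q$ is not light given $(\Lambda,S_{<i})$. Each of these five events confines $A_{E_i}$ or $B_{E_i}$ to a set of size at most $2^{d+10c}$ determined by $(\Lambda,S_{<i})$. If such an event has probability $\vartheta$ given $\Lambda$, the corresponding deficit is at least $\vartheta(d-10c)-1$. So the number $N_{\rm bad}$ of bad pairs has mean $O(\rho m)$.

Let $N_{\ne}$ count the pairs with $X_p\ne X_q$. The chain rule and Lemma 5 with $j=2$ give
$$I(X;S|\Lambda)\ge\mathbb E\sum_iI_*(X_{E_i};S_{E_i}|S_{<i})\ge c\,\mathbb E[N+N_{\ne}-2N_{\rm bad}]-3m .$$
By (12) and (13), $\mathbb EN_{\ne}=O(\rho m)$.

Let $\mathcal M$ consist of the pairs that are not bad and have $X_p=X_q$. Their signs are opposite, since otherwise $A_p=A_q$. The expected number of unmatched ports is $O(\rho m)$. Finally, $\mathcal M$ is determined by $\pi$ and a subset of $P$. By (11), $H(\mathcal M)\le I(X;S)+3m\le cm$. ∎

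## 5. An undecidable entropy problem

Take $(\Sigma,\Omega,\mathcal A,\lambda)$ from Theorem 3, and put $g=|\Sigma|$ and $\omega=|\Omega|$. Choose $k$ large enough for §§3–4 and such that
$$k\ge2\omega,\qquad k\ge\Delta+2,\qquad 2g\omega(C_1+3)k^{-1/10}<\lambda.\tag{14}$$
Only absolute constants enter besides the input data, so $k$ can be computed from $T$ and $\Delta$.

Each letter has $2g$ ports, indexed by $(a,\pm)$ for $a\in\Sigma$.

- A *right letter* $v\in\mathcal V$ consists of a name for each port.
- A *left letter* $u\in\mathcal U$ consists of a name for each port and a *tag* $\tau_w\in\{0,1\}^b$ for each $w\in\Omega$.

Let $\Omega_a=\{w\in\Omega:wa\in\Omega\}$. The tags of $u$ define the colours of its ports:
$$(a,+):\ \big(a,(\tau_{wa})_{w\in\Omega_a}\big),\qquad\quad(a,-):\ \big(a,(\tau_w)_{w\in\Omega_a}\big).$$
We encode these in $K$ bits by one injection, the same for both signs. This is possible because $k\ge2\omega$.

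The *shown tag* of $u$ is $\tau_1$ if $\{w:\tau_w=\tau_1\}\in\mathcal A$, and is $0^b$ otherwise. Define three functions.

- $\alpha(u)$ consists of the shown tag and the $2g$ own halves of $u$. It has $b+2gd$ bits.
- $\beta(v)$ consists of the $2g$ own halves of $v$. It has $2gd$ bits.
- $\zeta(u,v)\in\mathcal Z=\{0,1\}^{2gc}$ lists $\varphi((\text{colour},\text{left name}),\text{right name})$ for each port.

We apply these functions letter by letter to sequences $U\in\mathcal U^n$ and $V\in\mathcal V^n$, and write $Z=\zeta(U,V)$. Put $\theta=b+4gd-gc$.

**Proposition 7.**

(a) If $T$ halts, then for some $n$ there are independent $U,V$ with
$$H(\alpha(U))+H(\beta(V))-H(Z)\ge n(\theta-k).$$
Moreover, $\alpha(U)$ and $\beta(V)$ are uniform on binary affine spaces, and they determine $U$ and $V$ respectively.

(b) If $T$ does not halt, then for every $n$ and every joint law of $(U,V)$,
$$H(\alpha(U))+H(\beta(V))-I(U;V,Z)\le n(\theta-2k).$$

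*Proof of (a).* Take an action on $[n]$ with at most $n/b$ rejected points. The graph joining $i$ to each $wi\ne i$, for $w\in\Omega$, has maximum degree less than $\omega$. So we can give each point a fixed $\omega$-bit prefix in such a way that neighbours get different prefixes.

Extend each prefix to a $b$-bit string $\mathrm{id}(i)$. Use independent uniform bits if $i$ is accepted, and zeros otherwise. Give the $i$th left letter the tags $\tau_w(i)=\mathrm{id}(wi)$. Then $\tau_w(i)=\tau_1(i)$ exactly when $wi=i$. The shown tag is therefore $\mathrm{id}(i)$ at accepted points and $0^b$ elsewhere.

For each $i$ and $a$, give the ports $(i,a,+)$ and $(ai,a,-)$ the same uniform left name and the same uniform right name. All these choices are independent. Each half of each name is the own half of exactly one port. This proves the uniformity and determination claims, and gives
$$H(\alpha(U))\ge n(2gd+b-\omega-1),\qquad H(\beta(V))=2gdn .$$
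Paired ports have equal colours, since $\tau_{wa}(i)=\tau_w(ai)$. They therefore have equal values of $\varphi$, so $H(Z)\le gcn$. Since $k\ge\omega+1$, part (a) follows.

*Proof of (b).* Suppose the inequality fails. There are $m=2gn$ ports. At port $p$, let $X_p$ be the colour and left name, and let $S_p$ be the right name and the value of $\varphi$. Let $\sigma=(\sigma(i))_{i\le n}$ be the shown tags.

We have $I(X;S)\le I(U;V,Z)$ and $H(\alpha(U))\le H(\sigma)+H(A)$. Hence
$$[bn-H(\sigma)]+[dm-H(A)]+[dm-H(B)]+I(X;S)\le gcn+2kn\le(\tfrac12+\varepsilon)cm .$$
All four terms on the left are nonnegative. So $H(\sigma)\ge bn-cm$, and Theorem 6 provides a matching $\mathcal M$. We realize it jointly with $(U,V)$ using its conditional law given $(X,S)$.

Matched ports have equal colours and opposite signs. Thus each pair has the form $\{(i,a,+),(i',a,-)\}$. Set $ai=i'$, and extend these partial injections to permutations of $[n]$ by a fixed rule. This gives a random action determined by $\mathcal M$.

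Call $i$ *full* if all its ports are matched. If $i$ is full, equality of colours gives
$$\tau_{ws}(i)=\tau_w(si)\qquad\text{whenever }s\in\Sigma\cup\Sigma^{-1}\text{ and }w,ws\in\Omega .$$
Removing the letters of a reduced word one at a time from the right, we obtain
$$\text{every point of }\Omega i\text{ is full}\quad\Longrightarrow\quad\tau_w(i)=\tau_1(wi)\text{ for all }w\in\Omega.\tag{15}$$

Let $Q$ be the set of $i$ such that either $\sigma(i)=0^b$, or $\sigma(i)=\sigma(wi)$ for some $w\in\Omega$ with $wi<i$. For each $i$, one of $\omega+2$ symbols records that $i\notin Q$, that $\sigma(i)=0^b$, or such a word $w$. These symbols, the matching and the shown tags outside $Q$ determine $\sigma$. Thus
$$bn-cm\le H(\sigma)\le cm+n\log(\omega+2)+b(n-\mathbb E|Q|),$$
and so $\mathbb E|Q|\le3cm/b=3\varepsilon m$.

Suppose every point of $\Omega i$ is full and lies outside $Q$. Their shown tags are nonzero, so (15) gives $\sigma(wi)=\tau_1(wi)=\tau_w(i)$ for all $w\in\Omega$. If $wi\ne i$, then $\sigma(wi)\ne\sigma(i)$, since otherwise the larger of the two points would lie in $Q$. Therefore
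$$\{w\in\Omega:wi=i\}=\{w\in\Omega:\tau_w(i)=\tau_1(i)\}.$$
This set belongs to $\mathcal A$, because $\sigma(i)\ne0^b$. So $i$ is accepted.

Each $w$ acts bijectively. The expected number of rejected points is therefore at most $\omega(C_1\varepsilon^{1/10}+3\varepsilon)m$, which is less than $\lambda n$ by (14). Some finite action then rejects less than a fraction $\lambda$ of its points, contradicting Theorem 3. ∎

## 6. The channels

Fix a field $\mathbb F$ of size $2^\kappa$, large enough to identify $\mathcal U$ and $\mathcal V\times\mathcal Z$ with subsets of $\mathbb F$.

The next lemma makes a transmitter lose rate for any part of a signal that its message does not determine. It is a finite-field form of the aligned images argument of Davoodi and Jafar [23]. Products of vectors are coordinatewise.

**Lemma 8.** Let $U,\nu\in\mathbb F^n$ and $M$ be jointly distributed. Let $\Gamma$ be uniform on $\mathbb F^n$ and independent of them. Then
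$$H(\Gamma U+\nu\mid\Gamma,M)\ge H(U|M)-n .$$

*Proof.* Condition on a value of $M$. Write $\nu=\Psi(U)$, where $\Psi$ is a random function independent of $(U,\Gamma)$. Conditioning on $\Psi$ can only decrease the left side, so we may assume that $\Psi$ is fixed.

Put $Y=\Gamma U+\Psi(U)$. Two vectors at Hamming distance $j$ give the same $Y$ with probability at most $|\mathbb F|^{-j}$. The expected number of vectors consistent with $(Y,\Gamma)$ is therefore at most $(1+(|\mathbb F|-1)/|\mathbb F|)^n\le2^n$. Jensen's inequality gives $H(U|Y,\Gamma)\le n$. Finally, $H(Y|\Gamma)=H(U)-H(U|Y,\Gamma)$. ∎

### Proof of Theorem 1

The two inputs are $(u,\nu_1)\in\mathcal U\times\mathbb F$ and $(v,\nu_2)\in\mathcal V\times\mathbb F$. At each use, the channel computes $z=\zeta(u,v)$ and draws independent uniform $\Gamma_1,\Gamma_2\in\mathbb F$. Define
$$\begin{aligned}Y_1&=\big(\alpha(u),\ \Gamma_1,\ \Gamma_1\cdot u+\nu_1\big),\\ Y_2&=\big(\beta(v),\ \Gamma_2,\ \Gamma_2\cdot(v,z)+\nu_2\big),\\ Y_2'&=\big(\beta(v),\ \Gamma_2,\ \Gamma_2\cdot(v,0)+\nu_2\big).\end{aligned}$$

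| Model | Outputs |
|---|---|
| IC | The receivers see $Y_1$ and $Y_2$. |
| BC | The same, with one encoder choosing both inputs. |
| GMAC | The destination sees $(Y_1,Y_2')$, user 2 sees $z$, and user 1 sees nothing. |
| MAC-WT | The destination sees $(Y_1,Y_2')$, and the eavesdropper sees $z$. |

These channels are computable from $T$ and $\Delta$, and their transition probabilities are rational. Put $\theta^*=\theta+2\kappa-k$. Below, inputs and outputs denote blocks of length $n$.

**Converse.** Suppose $T$ does not halt, and consider any code of length $n$. Since $\Gamma_1$ is independent of the messages and inputs, Lemma 8 gives
$$I(M_1;Y_1)\le H(\alpha(U))+n(\kappa+1)-H(U|M_1).\tag{16}$$
In the same way,
$$I(M_2;Y_2)\le H(\beta(V))+n(\kappa+1)-H(V,Z|M_2),\tag{17}$$
$$I(M_2;Y_2')\le H(\beta(V))+n(\kappa+1)-H(V|M_2).\tag{18}$$

*BC and IC.* The messages are independent, so
$$I(U;V,Z)\le I(U,M_1;V,Z,M_2)\le H(U|M_1)+H(V,Z|M_2).$$
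Fano's inequality, (16) and (17) now give
$$n(R_1+R_2)\le H(\alpha(U))+H(\beta(V))-I(U;V,Z)+2n(\kappa+1)+o(n).\tag{19}$$

*GMAC and MAC-WT.* Here $(M_1,U,Y_1)$ is independent of $(M_2,V,Y_2')$. Hence $I(U;V,Z)=H(Z|V)$, and
$$I(M_1,M_2;Y_1,Y_2')=I(M_1;Y_1)+I(M_2;Y_2').$$
In the GMAC, secrecy gives
$$H(Z|V)=I(M_1;Z|V)+H(Z|V,M_1)\le o(n)+H(U|M_1).$$
In the MAC-WT, secrecy gives
$$H(Z|V)\le I(M_1,M_2;Z)+H(Z|M_1,M_2)\le o(n)+H(U|M_1)+H(V|M_2).$$
In both cases, Fano's inequality, (16) and (18) again give (19).

By (19), Proposition 7(b) and (14), each of the four channels satisfies
$$C\le\theta-2k+2\kappa+2\le\theta^*-\Delta .$$

**Achievability.** Suppose $T$ halts. Take $n,U,V$ from Proposition 7(a), and let $\nu_1,\nu_2$ be independent and uniform on $\mathbb F^n$. Treat $n$ channel uses as one symbol.

*IC and BC.* Point-to-point random coding, with interference treated as noise, achieves the following rates per block:
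$$I(U,\nu_1;Y_1)=H(\alpha(U))+n\kappa,\qquad I(V,\nu_2;Y_2)\ge H(\beta(V))+n\kappa-H(Z).$$
Their sum is at least $n\theta^*$. A code for the IC is also a code for the BC.

*GMAC and MAC-WT.* The destination recovers $U$ and $V$ from $\alpha(U)$ and $\beta(V)$, and then recovers $\nu_1$ and $\nu_2$, all without error. Each $\nu_j$ carries $n\kappa$ message bits. These are independent of $U$, $V$, $Z$ and the other user's data.

To send further bits, we use privacy amplification [24] in the following standard form. Let $(A,E)$ be a pair of finite random variables with $A$ uniform on a binary affine space, and let $0\le r<H(A|E)$. For $\ell$ independent copies, there are surjective affine maps $L$ onto $\lfloor\ell r\rfloor$ bits with $I(L(A^\ell);E^\ell)\to0$ as $\ell\to\infty$.

Apply this to $(\alpha(U),(V,Z))$ and to $(\beta(V),Z)$. Each user encodes a further uniform message $M_j'$ by choosing a uniform preimage under its map. The inputs then have exactly the intended product law. Hence
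$$I(M_1';V^\ell,Z^\ell)\to0,\qquad I(M_2';Z^\ell)\to0 .$$
The first limit gives strong secrecy in the GMAC, where user 1 observes nothing. The sum of the two quantities bounds $I(M_1',M_2';Z^\ell)$, which gives strong secrecy in the MAC-WT. The sum rate per block approaches
$$2n\kappa+H(U|V,Z)+H(V|Z)=2n\kappa+H(U)+H(V)-H(Z)\ge n\theta^* .$$
This proves Theorem 1. ∎

### Proof of Corollary 2

We may assume that $\Delta$ is an integer. Apply Theorem 1 with gap $2\Delta+2$. An approximation of $C$ to within $\Delta$ would then decide whether $T$ halts. This proves part 1.

For part 2, suppose such a formula exists. Let $C_{\max}$ be an integer at least the logarithm of the size of the joint input alphabet, so that $C\le C_{\max}$. Then $T$ fails to halt exactly when no feasible $(p,R_1,R_2)$ satisfies
$$R_1,R_2\ge0,\qquad\theta^*-\Delta-1\le R_1+R_2\le C_{\max}+\Delta .$$
Equivalently, the continuous function $\min_jF_j$ is negative everywhere on an explicit compact rational polytope. This function is computable and has a computable modulus of continuity there. So whenever it is negative everywhere, a search over finer and finer grids eventually certifies that fact. The non-halting machines would then be recursively enumerable, which is false. ∎
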